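# When are conformally covariant eigenvalues bounded in a conformal class?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ammann and Jammes showed that the first positive eigenvalue of a conformally covariant elliptic operator of order $k<n$ is unbounded on the unit-volume metrics of a conformal class, provided the operator is invertible on the cylinder. They conjectured that this hypothesis always holds. We prove their conjecture and extend their theorem to orders above the dimension. For operators with positive principal symbol, all normalized positive eigenvalues have finite supremum if and only if $k-n\in\{0,2,4,\dots\}$ and $k<2n$. In the other cases, for differential operators satisfying a unique continuation condition, we find the exact index at which unboundedness begins.

## 1. Introduction

Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $V\to M$ be a Hermitian vector bundle (real bundles are complexified). Let $P$ be a formally self-adjoint elliptic classical pseudodifferential operator of order $k>0$ on $V$. For $g=f^2g_0$ put
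$$P_g=f^{-\frac{n+k}2}\,P\,f^{\frac{n-k}2}.$$
On a conformal class, every conformally covariant elliptic operator in the sense of Ammann and Jammes [AJ] has this form. So do twisted Dirac operators and fractional GJMS operators.

Let $\lambda_j^+(g)$ and $\lambda_j^-(g)$ be the $j$-th positive and $j$-th negative eigenvalue of $P_g$, counted from $0$ outwards with multiplicity. We set them equal to $\pm\infty$ if they do not exist. We study
$$\Lambda_j=\sup_{g\in[g_0]}\lambda_j^+(g)\operatorname{Vol}(g)^{k/n}.$$

### Previously known results

* **Order $k<n$.** Ammann and Jammes [AJ, Theorem 1.3] proved that $\Lambda_1=\infty$ for conformally covariant elliptic differential operators that are invertible on $\mathbb S^{n-1}\times\mathbb R$. They checked this hypothesis for the Dirac, Yamabe and Paneitz operators, and conjectured it in general. Humbert, Petrides and Premoselli [HPP] obtain $\Lambda_1=\infty$ for all GJMS operators with $k<n$ by combining [AJ] with work of Case and Malchiodi [CM].
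* **Order $k=n$.** The bound $\Lambda_j\le Cj$ is due to Korevaar [Ko] for the Laplacian on surfaces. Following Pérez-Ayala's work on the Paneitz operator in dimension four [PA], Kim [Ki] proved it for all critical GJMS operators.
* **Order $k>n$.** I know of no earlier result deciding in general whether $\Lambda_j$ is finite, even for the Paneitz operator in dimension three.

### New results

**Theorem 1.** *Let $k<n$.*

*(a) Every conformally covariant elliptic operator of order $k$ and bidegree $(\frac{n-k}2,\frac{n+k}2)$ in the sense of [AJ] is invertible on $\mathbb S^{n-1}\times\mathbb R$.*

*(b) Let $P$ be any operator as in the first paragraph. Let $O\subset M$ be open and nonempty, $\varepsilon>0$, and $v\ge\operatorname{Vol}(g_0)$. There is $g\in[g_0]$, equal to $g_0$ outside $O$, such that*
$$\operatorname{Vol}(g)=v,\qquad \left|\frac1{\lambda_j^\pm(g)}-\frac1{\lambda_j^\pm(g_0)}\right|<\varepsilon\quad\text{for all }j.$$
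*In particular $\Lambda_1=\infty$.*

Part (a) is the conjecture of [AJ]. As there, the cylinder carries the spin structure of $\mathbb R^n\setminus\{0\}\subset\mathbb R^n$ when one is needed.

For general $k$ we introduce an integer. Let $K=\ker P$. Let $G:H^{-k/2}\to H^{k/2}$ be the Green operator, which vanishes on $K$ and inverts $P$ on $K^\perp$. For $p\in M$ let
$$D_p=\{\eta\in H^{-k/2}:\ \operatorname{supp}\eta\subset\{p\},\ \eta\perp K\}.$$
Its elements have the form $\sum_{|\alpha|<(k-n)/2}\eta_\alpha\partial^\alpha\delta_p$. Thus $D_p$ is finite-dimensional, and it is zero if $k\le n$.

Let $\nu(p)$ be the number of nonnegative eigenvalues of the Hermitian form $\langle G\eta,\eta\rangle$ on $D_p$, and put
$$\nu=\min_{p\in M}\nu(p).$$
Call the pair $(n,k)$ **rigid** if
$$k-n\in\{0,2,4,\dots\}\quad\text{and}\quad k<2n .$$

**Theorem 2.**

*(a) If $(n,k)$ is not rigid, then $\Lambda_j=\infty$ for every $j>\nu$.*

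*(b) If $(n,k)$ is rigid and $P$ has positive definite principal symbol, then there are $c,C>0$ with $c\,j^{k/n}\le\Lambda_j\le C\,j^{k/n}$ for all $j$.*

*(c) Suppose that $P$ is a differential operator with positive definite principal symbol, and that*

> (UC) *no nonzero element of $K$ vanishes to infinite order at a point.*

*Then $\Lambda_j<\infty$ for every $j\le\nu$.*

Under the hypotheses of (c), we therefore have a complete answer:
$$\boxed{\ \Lambda_j=\infty\iff (n,k)\text{ is not rigid and }j>\nu.\ }$$
Condition (UC) holds if $K=0$ or if $P$ has real analytic coefficients. Negative eigenvalues are allowed throughout.

For indefinite symbols with $k\ge n$ we prove only (a). Statement (b) can fail for such symbols, as shown in Section 7.

**Corollary 3.** *Let $P$ be the Paneitz operator of a closed three-manifold. Then $\Lambda_2=\infty$. Moreover, $\Lambda_1<\infty$ if and only if $\ker P=0$ and the Green function satisfies $G(p,p)\ge0$ for all $p$.*

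*If $g_0$ has positive scalar curvature and positive $Q$-curvature, then $\Lambda_1<\infty$ if and only if $(M,g_0)$ is conformally diffeomorphic to the round sphere.*

**Corollary 4.** *Let $P$ be the GJMS operator of even order $k$ on the round sphere $\mathbb S^n$.*

* *For $n$ even, $\Lambda_j<\infty$ if and only if $n\le k<2n$.*
* *For $n$ odd, $\Lambda_j<\infty$ if and only if $k>n$ and $j\le\binom{(n+k-1)/2}{n}$.*

**Sources of the methods.** We use a Birman–Schwinger reformulation. The metrics in Theorem 1(b) are thin versions of the Pinocchio metrics of [AJ]. The upper bounds start from the decomposition theorem of Grigor'yan, Netrusov and Yau [GNY], which develops Korevaar's method. The special role of even $k-n$, where a one-dimensional problem in $\log|x|$ appears, is familiar from polyharmonic Schrödinger operators; see Birman, Laptev and Solomyak [BLS].

## 2. Preliminaries

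Write
$$w=f^k,\qquad \theta=\frac nk,\qquad s=\frac{k-n}2,\qquad H=H^{k/2}(M;V),\qquad H'=H^{-k/2}(M;V).$$
Integrals, the pairing $\langle\cdot,\cdot\rangle$ and the $L^2$ norm $\|\cdot\|$ refer to $g_0$. Thus $\operatorname{Vol}(g)=\int w^\theta$.

If $s>0$, let $m$ be the largest integer with $m<s$. Then $H\subset C^m$. The letters $c,C$ denote positive constants that do not depend on $w$ or $j$.

Near every point there are coordinates in which the volume element is $dx$. After multiplying $g_0$ by a constant, we can therefore fix finitely many such charts, with image $B(0,10)\subset\mathbb R^n$, whose unit balls cover $M$. We trivialize $V$ unitarily over each chart.

Multiplication by $f^{n/2}$ shows that $P_g$ is unitarily equivalent to $w^{-1/2}Pw^{-1/2}$ on $L^2(g_0)$. This operator has kernel $w^{1/2}K$. Let $\Pi_w$ be the orthogonal projection onto $(w^{1/2}K)^\perp$. If $u\perp w^{1/2}K$, then $w^{-1/2}Pw^{-1/2}(w^{1/2}Gw^{1/2}u)=u$. Hence the reciprocals of the nonzero eigenvalues of $P_g$ are the nonzero eigenvalues of the compact self-adjoint operator
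$$T_w=\Pi_w\,w^{1/2}Gw^{1/2}\,\Pi_w .$$
The max–min principle gives
$$\frac1{\lambda_j^+(g)}=\sup_{\substack{F\subset L^2,\ F\perp K\\ \dim F=j}}\ \min_{0\ne h\in F}\frac{\langle Gh,h\rangle}{\|w^{-1/2}h\|^2}.\tag{1}$$

If the principal symbol is positive definite, then $P$ is bounded below. The number $d$ of nonpositive eigenvalues of $P_g$ is then the largest dimension of a space on which $\langle Pu,u\rangle\le0$. It is independent of $g$, and
$$\lambda_j^+(g)=\min_{\substack{F\subset H\\ \dim F=j+d}}\ \max_{0\neq u\in F}\frac{\langle Pu,u\rangle}{\int w|u|^2}.\tag{2}$$

## 3. Proof of Theorem 1

For $0<k<n$ we use Hardy's inequality on $\mathbb R^n$ (see [He]) and its dual:
$$\big\||x|^{-k/2}u\big\|\le C\|u\|_{H^{k/2}},\qquad \|h\|_{H^{-k/2}}\le C\big\||x|^{k/2}h\big\|.\tag{3}$$

**(a)** Let $P_e$ and $P_c$ be the operators associated with Euclidean space and with the cylinder $(\mathbb R^n\setminus\{0\},|x|^{-2}dx^2)$. For smooth $u$ supported in the unit ball, ellipticity gives
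$$\|u\|_{H^{k/2}}\le C\big(\|P_eu\|_{H^{-k/2}}+\|u\|\big).$$
If $u$ is supported in $B(0,\rho)$, then (3) gives $\|u\|\le C\rho^{k/2}\|u\|_{H^{k/2}}$. For a fixed small $\rho$, the last term can therefore be absorbed. Applying both inequalities in (3), we obtain
$$\big\||x|^{-k/2}u\big\|\le C\big\||x|^{k/2}P_eu\big\|,\qquad u\in C_c^\infty(B(0,\rho)).$$

Put $u=|x|^{-(n-k)/2}\varphi$. By conformal covariance, the inequality becomes
$$\|\varphi\|_{L^2(\mathrm{cyl})}\le C\|P_c\varphi\|_{L^2(\mathrm{cyl})}\tag{4}$$
for $\varphi$ compactly supported in the half-cylinder $0<|x|<\rho$.

The operators of [AJ] are functorial. Translations of the cylinder therefore lift to fibrewise isometries that commute with $P_c$, so (4) holds for all compactly supported smooth $\varphi$. These sections are dense in $H^k$, the domain on which $P_c$ is self-adjoint [AJ, §2.4]. Hence the spectrum of $P_c$ does not meet $(-1/C,1/C)$.

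**(b)** Choose $p\in O$ and a chart whose unit ball contains $p$. For $0<\delta<1$ put $w^{1/2}=1+\delta\psi$. Here $\psi$ is smooth, has compact support in $(O\cap B(0,1))\setminus\{p\}$, and satisfies $0\le\psi\le|x-p|^{-k/2}$.

Since $|x-p|^{-n}$ is not integrable, for each $\delta$ we can make $\int w^\theta$ arbitrarily large by the choice of $\psi$. Replacing $\psi$ by $t\psi$ for a suitable $t\in[0,1]$, we arrange that $\int w^\theta=v$.

By (3), multiplication by $w^{1/2}-1$ has norm at most $C\delta$ both from $H$ to $L^2$ and from $L^2$ to $H'$. The constant is independent of $\psi$. In the operator norm of $L^2$ it follows that
$$\|w^{1/2}Gw^{1/2}-G\|\le C\delta .$$
Also $\|w^{1/2}\phi-\phi\|\le C\delta\|\phi\|$ on the finite-dimensional space $K$. Hence $\|\Pi_w-\Pi_1\|\le C\delta$ for small $\delta$, and so $\|T_w-T_1\|\le C\delta$. The max–min principle for $\pm T_w$ finishes the proof. ∎

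## 4. Proof of Theorem 2(a)

The case $k<n$ is Theorem 1(b), and the pair $(n,n)$ is rigid. So assume $k>n$. Non-rigidity then means that $s\notin\mathbb N$ or $k\ge2n$.

Choose $p$ with $\nu(p)=\nu$, and let
$$H_p=\{u\in H:\ \partial^\alpha u(p)=0\text{ for }|\alpha|\le m\}.$$
Write $\rho=|x-p|$ and $\ell=\log(1/\rho)$. Put $\iota=1$ if $s\in\mathbb N$, and $\iota=0$ otherwise.

We have
$$\Big|e^{it}-\sum_{a=0}^m\frac{(it)^a}{a!}\Big|\le C\min(|t|^m,|t|^{m+1}).$$
Apply this in the Fourier inversion formula for $u\in H_p$, cut off inside the chart. By Cauchy–Schwarz, for $\rho<1/10$,
$$|u(x)|^2\le C\|u\|_H^2\int_{\mathbb R^n}\frac{\min\{(\rho|\xi|)^{2m},(\rho|\xi|)^{2m+2}\}}{(1+|\xi|)^{k}}\,d\xi\le C\rho^{2s}\ell^{\iota}\|u\|_H^2 .\tag{5}$$
The last step uses $m<s\le m+1$.

Define
$$W=(\rho^n\,\ell\log\ell)^{-k/n}\quad\text{for }0<\rho<1/10,$$
and $W=0$ elsewhere. Then $\int W^\theta=\infty$, whereas
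$$\int W\rho^{2s}\ell^\iota\,dx=C\int_{\log10}^\infty \ell^{\iota}(\ell\log\ell)^{-k/n}\,d\ell<\infty .$$
The last integral converges because $k/n>1$ when $\iota=0$, and $k/n\ge2$ when $\iota=1$.

There are therefore smooth weights $1\le w\le1+W$ of arbitrarily large volume. By (5), they all satisfy
$$\int w|u|^2\le C\|u\|_H^2\qquad(u\in H_p).\tag{6}$$
It suffices to bound $\lambda_j^+$ from below, uniformly in these weights, when $j>\nu$.

Let $h\in L^2$ satisfy $h\perp K$ and $\|w^{-1/2}h\|=1$. By (6), $h$ has norm at most $C$ as a functional on $H_p$. Write $H_p+K=H_p\oplus K_1$ with $K_1\subset K$. The projection of this sum onto $H_p$ is bounded, so $h$ also has norm at most $C$ on $H_p+K$.

The annihilator of $H_p+K$ is $D_p$. Thus, if $\eta$ is the orthogonal projection of $h$ onto $D_p$ in the Hilbert space $H'$, then
$$\|h-\eta\|_{H'}\le C .$$

Fix a subspace $D^-\subset D_p$ of codimension $\nu$ on which $\langle G\eta,\eta\rangle$ is negative definite. If $j>\nu$, every space $F$ in (1) contains an element $h$ with $\|w^{-1/2}h\|=1$ and $\eta\in D^-$. For this element,
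$$\langle Gh,h\rangle\le-c\|\eta\|_{H'}^2+C\|\eta\|_{H'}+C\le C'.$$
Hence $\lambda_j^+(g)\ge1/C'$. ∎

## 5. An annulus lemma and the proof of Theorem 2(b)

In this section $k\ge n$, and the principal symbol is positive definite.

For an annulus $A=\{\rho\le|x-p|<R\}$ with $0\le\rho<R<\infty$, write $2A=\{\rho/2\le|x-p|<2R\}$. We use the following case of [GNY, Theorem 1.1].

> Let $\mu$ be a finite non-atomic Borel measure on $\mathbb R^n$, and let $J\ge1$ be an integer. There are $J$ annuli $A_i$ such that the sets $2A_i$ are disjoint and $\mu(A_i)\ge c_n\,\mu(\mathbb R^n)/J$.

**Lemma 5.** *Suppose $\lambda_j^+(g)=1$. In one of the charts there is an annulus $A$, with $|p|<2$ and $0<\rho<R<1$, such that*
$$\int_Aw^\theta\ge \frac{c\operatorname{Vol}(g)}{j}\tag{7}$$
*and*
$$\int w|u|^2\le C\|u\|_H^2\quad\text{for all smooth }u\text{ supported in }2A.\tag{8}$$

*Proof.* Choose a chart whose unit ball has $g$-volume at least $c\operatorname{Vol}(g)$. Apply the quoted theorem to $\mu=1_{B(0,1)}w^\theta dx$ with $J=j+d+12^n$. Each resulting annulus has $\mu$-measure at least $c\operatorname{Vol}(g)/j$. In particular it meets $B(0,1)$.

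If such an annulus has $R\ge1$, it contains a point $x\in B(0,2)$ with $|x-p|\ge1/2$. Its double then contains $B(x,1/4)\subset B(0,3)$. By disjointness, at most $12^n$ of the annuli have $R\ge1$.

So $j+d$ of them have $R<1$. For these, $|p|<2$ and $2A\subset B(0,4)$. If an inner radius is zero, we increase it slightly, losing at most half of the measure.

Smooth sections $u_i$ with disjoint supports in $B(0,4)$ satisfy
$$\Big\|\sum u_i\Big\|_H^2\le C\sum\|u_i\|_H^2,$$
with $C$ independent of their number. Indeed, the squared Sobolev norm is equivalent to a sum of integrals of $|\partial^\beta u(x)|^2$ and, if $k/2\notin\mathbb N$, of $|\partial^\beta u(x)-\partial^\beta u(y)|^2$ against a positive kernel. For given $x,y$, at most two of the $u_i$ contribute.

Consequently $\langle Pu,u\rangle\le C_0\sum\|u_i\|_H^2$ for $u=\sum u_i$. If (8) with constant $C_0$ failed for all $j+d$ annuli, then (2) would give $\lambda_j^+(g)<1$. ∎

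For the annulus of Lemma 5, put $r_l=2^{-l/2}R$, and let $L$ be the largest integer with $r_L>\rho$. The shells
$$S_l=\{r_{l+1}\le|x-p|<r_l\},\qquad0\le l\le L,$$
cover $A$. Set
$$a_l=r_l^{2s}\int_{S_l}w,\qquad v_l=\int_{S_l}w^\theta .$$
Since $n(1-\theta)=2s\theta$, Hölder's inequality and (7) give
$$v_l\le Ca_l^\theta,\qquad \operatorname{Vol}(g)\le Cj\sum_{l=0}^Lv_l.\tag{9}$$
The normalization $\lambda_j^+(g)=1$ can always be achieved by scaling. Therefore **a uniform bound on $\sum v_l$ implies $\Lambda_j\le Cj^{k/n}$.**

Fix $\chi\in C_c^\infty(B(0,\sqrt2))$ with $\chi=1$ on $B(0,1)$, and put $\chi_l(x)=\chi((x-p)/r_l)$. For $0\le i<i'\le L+2$, the function $\chi_i-\chi_{i'}$ is supported in $2A$. It equals $1$ on $S_l$ whenever $i\le l\le i'-2$. We regard functions as sections by multiplying them by a fixed unit vector.

**Proof of Theorem 2(b).** Rigidity says that $s$ is a nonnegative integer and that $\frac12<\theta\le1$.

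Fix a coordinate index $a$ and put $\psi_i=(x_a-p_a)^s\chi_i$. By scaling,
$$\|\psi_i\|\le Cr_i^{k/2},\qquad\|\psi_i\|_{H^k}\le Cr_i^{-k/2}.$$
For $i\le i'$, the scalar product of $H^{k/2}(\mathbb R^n)$ therefore satisfies
$$|(\psi_i,\psi_{i'})_{H^{k/2}}|\le\|\psi_i\|_{H^k}\|\psi_{i'}\|\le C\,2^{-k(i'-i)/4}.\tag{10}$$

Let $\delta(l)=1+\min(l,L-l)$. For an integer $t\ge1$ with $2(t-1)\le L$, consider
$$u=\sum_{i=0}^{t-1}(\psi_i-\psi_{L+2-i}).$$
It is supported in $2A$, and $\|u\|_H^2\le Ct$ by (10). On each shell $S_l$ with $\delta(l)\ge t$, it equals $t(x_a-p_a)^s$.

Insert $u$ in (8) and sum over $a=1,\dots,n$. This gives
$$\sum_{\delta(l)\ge t}a_l\le \frac Ct .$$
The same inequality holds for larger $t$, since the sum is then empty.

At most $2t$ indices satisfy $t\le\delta(l)<2t$. By (9) and Hölder's inequality,
$$\sum_lv_l\le C\sum_{t=1,2,4,\dots}t^{1-\theta}\,t^{-\theta}\le C,$$
because $\theta>\frac12$. This proves the upper bound. The lower bound follows from Weyl's law for the single metric $g_0$. ∎

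## 6. Proof of Theorem 2(c)

We may assume $\nu\ge1$, so $k>n$. Since $k$ is an integer, $s-m\ge\frac12$.

We will show that if $w$ is substantial at two well-separated scales around $p$, then $\lambda_{\nu(p)}^+$ is small. The weight may be substantial only on irregular sets, so the test sections in (1) must be built on arbitrary measurable sets.

Throughout, $p$ lies in $\overline B(0,2)$ in one of the charts, and $0<r\le1$. All constants are uniform in $p$ and $r$.

### 6.1. Scaled norms and approximation

For a section $u$, a distribution $\eta=\sum_{|\alpha|\le m}\eta_\alpha\partial^\alpha\delta_p$, and a measurable set $E\subset\{r/2\le|x-p|\le r\}$, put
$$[u]_r=\max_{|\beta|\le m}\ \sup_{|x-p|\le2r}r^{|\beta|-s}|\partial^\beta u(x)|,$$
$$|\eta|_r=\sum_\alpha r^{s-|\alpha|}|\eta_\alpha|,\qquad \|u\|_E^2=r^{-k}\int_E|u|^2 .$$
Write $(\cdot,\cdot)_E$ for the scalar product of $\|\cdot\|_E$. Then
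$$|\langle\eta,u\rangle|\le|\eta|_r[u]_r,\qquad\|u\|_E\le C[u]_r,\qquad|\eta|_{r'}\le(r'/r)^{1/2}|\eta|_r\quad(r'\le r).\tag{11}$$

We need a space that behaves like a space of polynomials but contains $K$. Let $J\phi$ be the Taylor polynomial of $\phi$ at $p$ of degree $N$. For a polynomial $q$ in $x-p$, let $|q|$ be the Euclidean norm of its coefficients.

By (UC) and compactness of the product of $\overline B(0,2)$ with the unit sphere of $K$, we can fix $N\ge k$ such that
$$|J\phi|\ge c\|\phi\|\quad\text{for all }\phi\in K\text{ and all }p.$$

Let $\mathcal P$ be the space of vector-valued polynomials of degree at most $N$. Each $q\in\mathcal P$ is uniquely $J\phi+q^\perp$, with $\phi\in K$ and $q^\perp\perp JK$. Define
$$\tilde q=\phi+q^\perp,\qquad \mathcal T=\{\tilde q:q\in\mathcal P\}.$$
This is a finite-dimensional space of sections over the chart, and it contains the restrictions of all elements of $K$. Taylor's theorem and the inequality $|q|\le Cr^{s-N}[q]_r$ give
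$$[\tilde q-q]_r\le Cr^{N+1-s}|q|\le Cr[q]_r.\tag{12}$$

**Lemma 6.** *For $u\in H$ and $\eta\in D_p$,*
$$\inf_{\phi\in\mathcal T}[u-\phi]_r\le C\|u\|_H,\qquad \inf_{\phi\in\mathcal T}[G\eta-\phi]_r\le C|\eta|_r.\tag{13}$$
*More precisely, there is $q_\eta\in\mathcal P$ with*
$$[G\eta-q_\eta]_r\le C|\eta|_r,\qquad|q_\eta|\le Cr^{s-k+1}|\eta|_r,\qquad[\tilde q_\eta-q_\eta]_r\le Cr|\eta|_r.\tag{14}$$

*Proof.* We use three standard facts about the Zygmund spaces $C_*^\sigma=B^\sigma_{\infty,\infty}$; see [Ta, Chapter 13, §8].

* The space $H$ embeds in $C_*^s$.
* The distributions $\partial^\alpha\delta_p$ are bounded in $C_*^{-n-|\alpha|}$, uniformly in $p$.
* The pseudodifferential operator $G$, of order $-k$, maps $C_*^\sigma$ boundedly to $C_*^{\sigma+k}$.

Let $u$ have norm at most $1$ in $C_*^\sigma$, where $m<\sigma\le k-n$. Note that $\sigma<k-1$, since $n\ge2$. Cut $u$ off outside $B(0,5)$ and take its Littlewood–Paley decomposition $u=\sum_{l\ge0}u_l$. Then $\|\partial^\beta u_l\|_\infty\le C_\beta2^{l(|\beta|-\sigma)}$.

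Put $u^\flat=\sum_{2^l\le1/r}u_l$. Summing geometric series gives
$$[u-u^\flat]_r\le Cr^{\sigma-s},\qquad\|u^\flat\|_{C^{k-1}}\le Cr^{\sigma-k+1},\qquad\|u^\flat\|_{C^k}\le Cr^{\sigma-k}.$$
Let $q$ be the Taylor polynomial of $u^\flat$ at $p$ of degree $k-1$. By Taylor's theorem and (12),
$$[u-q]_r\le Cr^{\sigma-s},\qquad|q|\le Cr^{\sigma-k+1},\qquad[\tilde q-q]_r\le Cr^{\sigma-s+1}.$$

Taking $\sigma=s$ proves the first part of (13). Applying these estimates to each $G(\eta_\alpha\partial^\alpha\delta_p)$ with $\sigma=2s-|\alpha|$, and summing, proves (14). The second part of (13) follows from (14). ∎

### 6.2. Lower bounds on measurable sets

The Remez inequality of Brudnyi and Ganzburg [BG] states the following. If $q$ is a real polynomial of degree at most $a$, and $E$ is a subset of positive measure of a ball $B\subset\mathbb R^n$, then
$$\sup_{x\in B}|q(x)|\le(4n|B|/|E|)^a\sup_{x\in E}|q(x)|.$$
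Apply it componentwise on the part of $E$ where $|q(x)|^2$ is at most twice its mean. This part has measure at least $|E|/2$. For vector-valued polynomials we obtain
$$\sup_{x\in B}|q(x)|\le C_a\Big(\frac{|B|}{|E|}\Big)^a\Big(\frac1{|E|}\int_E|q(x)|^2dx\Big)^{1/2}.\tag{15}$$

**Lemma 7.** *There is $b\ge1$ with the following property. Let $0<\tau\le\frac12$, $\varepsilon=\tau^b$ and $r\le\varepsilon$. Let $E\subset\{r/2\le|x-p|\le r\}$ have measure at least $\tau r^n$. Then, for all $\phi\in\mathcal T$ and $\eta\in D_p$,*
$$\|\phi\|_E\ge\varepsilon[\phi]_r,\tag{16}$$
$$\|G\eta-\phi\|_E\ge\varepsilon|\eta|_r.\tag{17}$$

*Proof.* Since $\tau\le\frac12$, constants can be absorbed into powers of $\tau$. The exponents $b_1,b_2$ below do not depend on $b$, which is chosen last.

*Step 1: proof of (16).* By (15) and equivalence of norms on $\mathcal P$ after rescaling, $\|q\|_E\ge c\tau^{N+1/2}[q]_r$ for $q\in\mathcal P$. If $b$ is large, the error in (12) can be absorbed. We get
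$$\|\tilde q\|_E\ge\tau^{b_1}\max\{[q]_r,[\tilde q]_r\}\tag{18}$$
for a fixed $b_1$. This gives (16).

*Step 2: a high derivative of $G\eta$ is bounded below.* Normalize $|\eta|_r=1$, and put
$$U(y)=r^{-s}(G\eta-q_\eta)(p+ry),\qquad|y|<2.$$
By (14), $|U|\le C$.

Write $P=\sum_{|\beta|\le k}A_\beta(x)\partial^\beta$, and let $P^{(r)}=\sum r^{k-|\beta|}A_\beta(p+ry)\partial_y^\beta$. Since $\eta\perp K$, we have $PG\eta=\eta$. Therefore
$$P^{(r)}U=\sum_\alpha r^{s-|\alpha|}\eta_\alpha\partial^\alpha\delta_0-r^{k-s}(Pq_\eta)(p+ry).\tag{19}$$
By (14), the last term is $O(r)$, together with each of its derivatives. Interior elliptic estimates now bound each derivative of $U$ on compact subsets of $\{0<|y|<2\}$, uniformly in $p,r,\eta$.

We claim that there is an integer $N_1>N$ such that, whenever $r\le1/N_1$,
$$\max_{N<|\beta|\le N_1}|\partial^\beta U(y)|\ge\frac1{N_1}\qquad\text{for all }\tfrac12\le|y|\le1.\tag{20}$$

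Suppose not. Take counterexamples with $N_1\to\infty$, so that $r\to0$. Along a subsequence, the chart is fixed, the points $p$ and $y$ converge, and the coefficients $r^{s-|\alpha|}\eta_\alpha$ converge. We may also assume that $U$ converges to some $U_\infty$, smoothly on compact subsets of the punctured ball. Since $|U|\le C$, the convergence also holds in $L^1(B(0,2))$.

Passing to the limit in (19) gives $P_\infty U_\infty=\eta_\infty$. Here $P_\infty$ is elliptic with constant coefficients. The distribution $\eta_\infty$ is supported at $0$, and it is nonzero because $|\eta|_r=1$.

Thus $U_\infty$ is real analytic on the punctured ball, which is connected because $n\ge2$. All its derivatives of order greater than $N$ vanish at one point. So $U_\infty$ agrees almost everywhere on $B(0,2)$ with a polynomial. Then $P_\infty U_\infty$ is smooth, a contradiction. This proves (20).

*Step 3: distance from polynomials.* Let $\hat E=(E-p)/r$, so $|\hat E|\ge\tau$. For $0<\rho\le\frac14$, cover $\hat E$ by at most $C\rho^{-n}$ balls of radius $\rho$ centred in $\hat E$. One of them, $B=B(y_0,\rho)$, satisfies $|\hat E\cap B|\ge c\tau\rho^n$.

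Let $\Theta$ be the Taylor polynomial of $U$ at $y_0$ of degree $N_1$. Let $q$ be any polynomial of degree at most $N$. By (20), $\sup_{y\in B}|\Theta(y)-q(y)|\ge c\rho^{N_1}$. By (15), the root mean square of $\Theta-q$ on $\hat E\cap B$ is at least $c\tau^{N_1}\rho^{N_1}$.

On the other hand, $|U(y)-\Theta(y)|\le C\rho^{N_1+1}$ on $B$. Choose $\rho=c'\tau^{N_1}$ with $c'$ small. Then $\|U-q\|_{L^2(\hat E)}\ge\tau^{b_2}$ for a fixed $b_2>0$. Scaling back gives
$$\|G\eta-q\|_E\ge\tau^{b_2}\qquad\text{for all }q\in\mathcal P.\tag{21}$$

*Step 4: distance from $\mathcal T$.* Let $q\in\mathcal P$. To prove (17) for $\phi=\tilde q$, we may assume $\|G\eta-\tilde q\|_E\le1$. Then $\|\tilde q-\tilde q_\eta\|_E\le C$ by (14), and hence $[q-q_\eta]_r\le C\tau^{-b_1}$ by (18).

By (12), applied to $q-q_\eta$, and by (14),
$$\|\tilde q-q\|_E\le Cr\tau^{-b_1}.$$
For large $b$ this is at most $\tau^{b_2}/2$. Then (21) gives $\|G\eta-\tilde q\|_E\ge\tau^{b_2}/2\ge\varepsilon$. ∎

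### 6.3. Two scales produce small eigenvalues

Call a radius $r$ **$\tau$-active** at $p$ if the set
$$E_r=\{x:\ r/\sqrt2\le|x-p|<r,\ \ w(x)\ge\tau r^{-k}\}$$
has measure at least $\tau r^n$.

**Proposition 8.** *There is $b_*\ge1$ with the following property. Let $\nu(p)\ge1$ and $0<\tau\le\frac12$. Suppose that $r$ and $r'$ are $\tau$-active at $p$, with $r\le\tau^{b_*}$ and $r'\le\tau^{b_*}r$. Then $\lambda^+_{\nu(p)}(g)<1$.*

*Proof.* Take $b_*\ge b$, and put
$$\varepsilon=\tau^b,\qquad \kappa=(r'/r)^{1/2},\qquad E=E_r,\qquad E'=E_{r'}.$$
The sets $E$ and $E'$ are disjoint. Lemma 7 applies to both, with $\|\cdot\|_{E'}$ defined using $r'$.

Let $Z\subset D_p$ be a subspace of dimension $\nu(p)$ on which $\langle G\eta,\eta\rangle\ge0$. For $\eta\in Z$ we define two objects, both linear in $\eta$.

* Let $\phi_\eta\in\mathcal T$ satisfy $(\phi_\eta,\phi)_{E'}=\langle\eta,\phi\rangle$ for all $\phi\in\mathcal T$. It exists and is unique by (16).
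* Let $z_\eta\in L^2(E)$ be the component of $G\eta|_E$ orthogonal to $\mathcal T|_E$.

Set
$$h'=(r')^{-k}1_{E'}\phi_\eta,\qquad h''=\kappa r^{-k}1_Ez_\eta,\qquad h=h'+h''.$$
Both $h'-\eta$ and $h''$ annihilate $\mathcal T$, and hence $K$. Since $\eta\perp K$, we have $h\perp K$.

Normalize $|\eta|_r=1$, so that $|\eta|_{r'}\le\kappa$. By (11), (13) and Lemma 7,
$$\|\phi_\eta\|_{E'}\le\kappa/\varepsilon,\qquad\varepsilon\le\|z_\eta\|_E\le C.$$
The lower bounds for $w$ on $E$ and $E'$ therefore give
$$\|w^{-1/2}h\|^2\le\tau^{-1}\big(\|\phi_\eta\|_{E'}^2+\kappa^2\|z_\eta\|_E^2\big)\le C\tau^{-1}\varepsilon^{-2}\kappa^2.\tag{22}$$

Since $h'-\eta$ and $h''$ annihilate $\mathcal T$, for every $u\in H$ we have
$$|\langle h'-\eta,u\rangle|\le\frac{C\kappa}\varepsilon\inf_{\phi\in\mathcal T}[u-\phi]_{r'},\qquad|\langle h'',u\rangle|\le C\kappa\inf_{\phi\in\mathcal T}[u-\phi]_r .$$
Put $e=h-\eta$. By (13), it follows that
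$$\|e\|_{H'}\le \frac{C\kappa}\varepsilon,\qquad|\langle h'-\eta,G\eta\rangle|\le\frac{C\kappa}{\varepsilon}|\eta|_{r'}\le\frac{C\kappa^2}\varepsilon .$$
In contrast, the outer part contributes a term of first order in $\kappa$:
$$\langle h'',G\eta\rangle=\kappa\|z_\eta\|_E^2\ge\kappa\varepsilon^2.$$
Hence
$$\langle Gh,h\rangle=\langle G\eta,\eta\rangle+2\operatorname{Re}\langle e,G\eta\rangle+\langle Ge,e\rangle\ge2\kappa\varepsilon^2-C\kappa^2\varepsilon^{-2}.\tag{23}$$

If $\kappa\le c\tau\varepsilon^4$ with $c$ small, then (22) and (23) give $\langle Gh,h\rangle>\|w^{-1/2}h\|^2$. Since $\kappa\le\tau^{b_*/2}$, this condition holds for a sufficiently large fixed $b_*$.

In particular, the linear map $\eta\mapsto h$ is injective. Using its image as the space $F$ in (1) proves the proposition. ∎

### 6.4. End of the proof

Let $j\le\nu$, and normalize $\lambda_j^+(g)=1$. Take the annulus of Lemma 5, with centre $p$ and shells $S_l$. Testing (8) with $\chi_l-\chi_{l+2}$, whose squared $H$-norm is at most $Cr_l^{-2s}$, gives $a_l\le C$. By (9), also $v_l\le C$.

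Let $0<\tau\le\frac12$. If $r_l$ is not $\tau$-active, split $S_l$ into $E_{r_l}$ and its complement. Hölder's inequality on $E_{r_l}$ gives
$$v_l\le C\tau^\theta+a_l^\theta\,\tau^{1-\theta}\le C\tau^\gamma,\qquad\gamma=\min(\theta,1-\theta)>0.$$

At most $C\log(1/\tau)$ of the radii $r_l$ exceed $\tau^{b_*}$. Since $\lambda^+_{\nu(p)}(g)\ge\lambda_j^+(g)=1$, Proposition 8 shows that any two of the remaining $\tau$-active radii differ by a factor of at most $\tau^{-b_*}$. So at most $C\log(1/\tau)$ of the radii $r_l$ are $\tau$-active.

Taking $\tau=2^{-i}$, we obtain
$$\#\{l:\ v_l>C2^{-\gamma i}\}\le C'i\qquad(i\ge1).$$
Together with $v_l\le C$, this yields
$$\sum_lv_l\le C\sum_{i\ge1}i\,2^{-\gamma i}\le C .$$
By (9), $\Lambda_j<\infty$. ∎

## 7. The corollaries and an example

**Proof of Corollary 4.** On spherical harmonics of degree $l$, the GJMS operator has eigenvalue $\prod_{i=0}^{k-1}(l-s+i)$; see [Br]. Its symbol is positive and its coefficients are analytic, so all parts of Theorem 2 are available. For $k\le n$ we have $\nu=0$. It remains to compute $\nu$ for $k>n$.

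If $n$ is even, $K$ consists of the restrictions of the polynomials on $\mathbb R^{n+1}$ of degree at most $s$. These realize every $m$-jet at every point. Thus $D_p=0$ and $\nu=0$. The pair $(n,k)$ is rigid exactly when $n\le k<2n$.

If $n$ is odd, the pair is never rigid, $K=0$, and $k-n=2m+1$. The fundamental solution of $\Delta^{k/2}$ on $\mathbb R^n$ is a multiple of $|x|^{k-n}$. By stereographic projection, $G(x,y)$ is a multiple of $|x-y|^{2m+1}$, where $|x-y|$ is the chordal distance.

This kernel is of class $C^{2m}$, and its derivatives of order at most $2m$ vanish on the diagonal. So the form $\langle G\eta,\eta\rangle$ vanishes identically on $D_p$. Hence $\nu=\dim D_p=\binom{n+m}n$. ∎

**Proof of Corollary 3.** The pair $(3,4)$ is not rigid, and $m=0$. Thus $D_p\subset\mathbb C\delta_p$ and $\nu\le1$, which gives $\Lambda_2=\infty$.

If $K\ne0$, then $D_p=0$ at any point where some element of $K$ does not vanish, so $\nu=0$. If $K=0$, then (UC) holds, and $\nu=1$ exactly when $G(p,p)\ge0$ for all $p$. Theorem 2 gives the stated criterion.

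Hang and Yang [HY] proved the following. If a closed three-manifold has positive scalar curvature and positive $Q$-curvature, then $K=0$, and $G(p,p)<0$ unless the manifold is conformally diffeomorphic to the round sphere. The round sphere is covered by Corollary 4. ∎

**Positivity of the symbol cannot be dropped from Theorem 2(b).** On a flat two-dimensional torus, consider
$$P=\begin{pmatrix}\partial_1^2-\partial_2^2&2\partial_1\partial_2\\2\partial_1\partial_2&\partial_2^2-\partial_1^2\end{pmatrix}.$$
The pair $(2,2)$ is rigid. We have $P^2=\Delta^2$, and $K$ consists of the constant sections.

The fundamental solution $\Omega=P\big(\frac1{8\pi}|x|^2\log|x|\cdot\mathrm{Id}\big)$ is even and smooth away from $0$. It is homogeneous of degree $0$, because $P(|x|^2\,\mathrm{Id})=0$. The Green function is therefore bounded. Near the diagonal it equals $\Omega(x-y)+\Psi(x-y)$, with $\Psi$ smooth.

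Let $w_\delta$ be a smooth positive probability density at $L^1$-distance at most $\delta$ from the uniform probability density on $[0,\delta]\times[0,\delta^2]$. The corresponding metric has volume $1$. With the constant matrix $A=\Omega(e_1)+\Psi(0)$, dominated convergence gives
$$\iint|G(x,y)-A|^2\,w_\delta(x)w_\delta(y)\,dx\,dy\longrightarrow0\qquad(\delta\to0).$$
The operator with kernel $w_\delta^{1/2}(x)Aw_\delta^{1/2}(y)$ has range in $w_\delta^{1/2}K$, so $\Pi_{w_\delta}$ annihilates it. Hence $T_{w_\delta}\to0$ in Hilbert–Schmidt norm, and $\Lambda_1=\infty$.
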